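\documentclass[reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bU}{\overline{\mathcal U}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\be}{\mathbf e}
\begin{document}
\title[The Galerkin method at wave breaking]{The standard Galerkin method for the shallow water equations at wave breaking: sharp error estimates and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{65M60, 65M15, 35L67, 35Q53, 37K60}
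\keywords{Shallow water equations, standard Galerkin method, error estimates, gradient catastrophe, Dubrovin's universality conjecture}

\begin{abstract}
We study the standard Galerkin semidiscretization of the one-dimensional shallow water equations, and of their symmetric variant, for smooth data whose solution breaks in the generic way at a non-sonic point. For smooth splines of order $r\ge2$ on a uniform mesh we prove that the method converges up to and including the breaking time. At that time its error is of exact order $h^{5r/(6r+1)}$ in $L^2$ and $h^{2r/(6r+1)}$ in $L^\infty$. In a shrinking neighbourhood of the breaking point, which extends past the breaking time, the rescaled Galerkin solution converges to a universal profile. This profile is a distinguished solution of $\cU_T+\cU\cU_X+\partial_X^{2r+1}\cU=0$, and depends neither on the data nor on the flux. The proof uses no integrability and applies to a class of centred schemes for $2\times2$ hyperbolic systems. For second-order schemes the profile solves the second equation of the Painlev\'e~I hierarchy. This proves Dubrovin's universality conjecture, with the conjectured remainder, for Fermi--Pasta--Ulam chains with convex potential and for the Hamiltonian central-difference shallow water lattice.
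\end{abstract}
\maketitle

\section{Introduction}
We ask what the standard Galerkin method computes when a solution of the \emph{shallow water equations}
\begin{equation}
\eta_t+u_x+(\eta u)_x=0,\qquad u_t+\eta_x+uu_x=0 \tag{SW}\label{sw}
\end{equation}
breaks. Here $1+\eta$ is the depth of the water and $u$ is its velocity. We treat at the same time the \emph{symmetric} variant of \cite{ad},
\begin{equation}
\eta_t+u_x+\tfrac12(\eta u)_x=0,\qquad u_t+\eta_x+\tfrac32uu_x+\tfrac12\eta\eta_x=0. \tag{SSW}\label{ssw}
\end{equation}
A smooth solution $U=(\eta,u)$ of either system generally has a finite life span. At its end $U_x$ becomes infinite, while $U$ is still continuous.

Antonopoulos and Dougalis, \cite{ad}, building on \cite{d} and \cite{tw}, analyzed the Galerkin approximations $U_h$ of both systems. On uniform meshes they obtained $L^2$ errors of $O(h^2)$ for piecewise linear functions between walls, and of $O(h^r)$ for periodic splines of order $r$. Later work treats higher-order time stepping, \cite{adk}, and entropy-conservative or entropy-stable methods for general systems, \cite{ra}, \cite{cls}. All these results require a solution that is smooth on a closed time interval, and their constants blow up as the breaking time is approached. They do not say whether the method converges at that time. Nor do they describe the onset of the oscillations that nondissipative schemes produce afterwards, cf.\ \cite{gl}.

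We answer both questions. Put the origin of time at the breaking time, and suppose that $U$ breaks in the generic way at a point $x_*$ where the characteristic speed $\lambda_*$ is not zero. For smooth splines of order $r\ge2$ on a uniform mesh we prove that
\begin{equation}
\max_{t\le0}\|U-U_h\|\le Ch^{\frac{5r}{6r+1}},\qquad \max_{t\le0}\|U-U_h\|_\infty\le Ch^{\frac{2r}{6r+1}}. \label{11}
\end{equation}
At $t=0$ the two errors, divided by these powers of $h$, have positive limits. For piecewise linear functions the exponents are $10/13$ and $4/13$. Near the breaking point, for $t$ of either sign, we show that
\begin{equation}
U_h(x,t)=U_*+a\,\cU\Bigl(\frac{x-x_*-\lambda_*t}{ba^3},\frac{t}{ba^2}\Bigr)\be_*+O\bigl(h^{\frac{2r+2}{6r+1}}\bigr). \label{12}
\end{equation}
The state $U_*$, the eigenvector $\be_*$ and the number $b>0$ are read off from the exact solution, and $a$ is an explicit multiple of $h^{2r/(6r+1)}$. The function $\cU$ depends only on $r$.

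Formula \eqref{12} is a universality statement of the kind conjectured by Dubrovin, \cite{du1}. His conjecture concerns generic Hamiltonian perturbations, with small parameter $h$, of a hyperbolic equation. It asserts that near the first gradient catastrophe the solution is given, up to $O(h^{4/7})$, by $h^{2/7}$ times a fixed solution of the fourth-order Painlev\'e equation $P_I^2$. That function had been used for the Korteweg--de Vries (KdV) equation in \cite{gp} and \cite{su}, and its existence was proved in \cite{cv}. The conjecture was extended to two-component systems, Fermi--Pasta--Ulam chains among them, in \cite{du2} and \cite{dgkm}, and it was tested numerically in \cite{dgk}. Claeys and Grava proved it for the KdV equation and its hierarchy by Riemann--Hilbert methods, \cite{cg1}, \cite{cg2}. For nonintegrable equations the rigorous results known to us, such as \cite{mr}, stop before the catastrophe. The corresponding problem for \emph{viscous} regularizations is better understood, cf.\ \cite{il}, \cite{chg}, \cite{acg}. Our proof rests on energy estimates, and it gives the conjectured formula for a class of lattices that need not be integrable.

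In Section 2 we state the hypothesis on the solution and place the Galerkin method in a class of centred schemes, for which all results are proved. In Section 3 we construct $\cU$. In Section 4 we join $\cU$ to the exact solution to obtain an approximate solution of the scheme.

The main obstacle is that the discrete energy estimate allows errors to grow like $|t|^{-C_0}$. The constant $C_0$ depends on the scheme, and we have no useful bound for it. We therefore prove a separate estimate, with a controlled exponent, for the linearized \emph{differential} equation, using weights like those of Goodman, \cite{go}. With it we correct the approximate solution until its residual outweighs any such growth. The idea of trading consistency for stability is due to Strang, \cite{st}, and was used against growing perturbations by Grenier, \cite{gr}.

Section 5 contains the discrete estimate and the main results, Theorems \ref{T1} and \ref{T2}. In Section 6 we discuss wall boundary conditions, Dubrovin's conjecture, and the limits of the analysis.

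We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2$, $\|\cdot\|_m$ for the norm of $H^m$, and $\|\cdot\|_\infty$ for that of $L^\infty$. The underlying set is a circle $\T$, an interval, or $\R$. We put $t_-=\max(-t,0)$. Constants $c,C$ are positive and independent of $h$, which is always taken sufficiently small.

\section{Semidiscretization on uniform meshes and breaking solutions}
Consider a $2\times2$ system
\begin{equation}
U_t+F(U)_x=0,\qquad x\in\T, \label{21}
\end{equation}
where $F$ is $C^\infty$ on an open set $\cD\subset\R^2$ and $A=F'$ has distinct real eigenvalues $\lambda,\mu$. We assume that there are Riemann invariants $R=(w,z)$ which are smooth coordinates on $\cD$. Thus $R'A=\operatorname{diag}(\lambda,\mu)R'$, and every smooth $\cD$-valued function $V$ satisfies
\begin{equation}
R'(V)\bigl(V_t+F(V)_x\bigr)=(w_t+\lambda w_x,\ z_t+\mu z_x),\qquad (w,z)=R(V). \label{22}
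\end{equation}
For \eqref{sw} we take $\cD=\{1+\eta>0\}$ and $w,z=u\pm2\sqrt{1+\eta}$. For \eqref{ssw} we take $\cD=\{2+\eta>0\}$ and $w,z=\sqrt{u^2+(2+\eta)^2}\pm u$. In both cases $F$ is a quadratic polynomial.

The data $U_0$ are given at $t=-T_0<0$. Our hypothesis on the solution is the following.

\smallskip\noindent
(B) \emph{$U$ takes its values in a compact subset of $\cD$. It is a $C^\infty$ solution of \eqref{21} on $\T\times[-T_0,0]$ outside a finite, nonempty set of breaking points $(x_*,0)$. Near each of them, after exchanging the two families if necessary and multiplying $w$ by a constant, $U$ is given by
\[
x=\cX(\alpha,t),\qquad w=w_*+\alpha,\qquad z=\cZ(\alpha,t).
\]
Here $\cX,\cZ$ are $C^\infty$ near $(0,0)$ in $t\le0$ and, with $U_*=U(x_*,0)$,}
\[
\cX(\alpha,0)=x_*-b\alpha^3+O(\alpha^4),\quad b>0,\qquad \lambda_w(U_*)=1,\qquad \lambda_*:=\lambda(U_*)\ne0 .
\]
Apart from the non-sonic condition $\lambda_*\neq0$, this is the usual nondegenerate cusp by which a shock is born, cf.\ \cite{le}, \cite{al}, \cite{ko}. For example, let $z$ be constant and put $g=\lambda(U_0)$. Then (B) holds if $\min g'=-1/T_0$ is attained only at points where $g'''>0$ and $g\ne0$.

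We denote by $\be_*$ the value of $\partial U/\partial w$ at $U_*$, so that $A(U_*)\be_*=\lambda_*\be_*$. For \eqref{sw}, $\be_*=\frac23(\pm\sqrt{1+\eta_*},1)$. In the variables $(\alpha,t)$ the system reads
\begin{equation}
\cX_t=\lambda,\qquad \cX_\alpha\cZ_t+(\mu-\cX_t)\cZ_\alpha=0 . \label{23}
\end{equation}
In particular $\cZ_\alpha=\cZ_{\alpha\alpha}=0$ and $\cX_{\alpha t}=1$ at the origin.

Let $S_h$ be the space of smooth periodic splines of order $r\ge2$, i.e.\ of degree $r-1$, on a uniform mesh of length $h$. Let $\phi_j$ be its B-splines, with centres $x_j=x_0+jh$ and $\sum_j\phi_j=1$. The \emph{standard Galerkin semidiscretization} is the function $U_h=\sum_jY_j(t)\phi_j\in S_h^2$ such that
\begin{equation}
(U_{ht}+F(U_h)_x,\phi)=0,\qquad (U_h(-T_0)-U_0,\phi)=0,\qquad\forall\phi\in S_h. \label{24}
\end{equation}

More generally, by a \emph{centred scheme of order $2n$} we mean a system
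\begin{equation}
\dot Y+\cN(Y)=0,\qquad \cN(Y)=D_hF(Y)+B_h(Y,Y), \label{25}
\end{equation}
for periodic sequences $Y=(Y_j)$, where
\[
(D_hG)_j=\frac1h\sum_kd_kG_{j+k},\qquad B_h(Y,Z)_j=\frac1h\sum_{k,l}c_{kl}B(Y_{j+k}-Y_{j+l},Z_{j+k}-Z_{j+l}).
\]
Here $B:\R^2\times\R^2\to\R^2$ is symmetric and bilinear. The real coefficients decay exponentially and satisfy
\begin{equation}
d_{-k}=-d_k,\quad c_{-k,-l}=-c_{kl},\quad \sum_kd_ke^{ik\xi}=i\xi+\beta(i\xi)^{2n+1}+O(\xi^{2n+3}),\quad\beta\ne0,\quad n\ge1. \label{26}
\end{equation}
The order thus refers to the linear dispersion relation. We take initial values
\begin{equation}
Y_j(-T_0)=U_0^h(x_j),\qquad\text{where }\ \|U_0^h-U_0\|_m\le C_mh^2\ \text{ for all }m. \label{27}
\end{equation}
We again write $U_h=\sum Y_j\phi_j$. For a difference scheme we use $r=2$ in this formula.

\begin{lemma}\label{L21}
If $F$ is a quadratic polynomial, then \eqref{24} is of the form \eqref{25}--\eqref{27} with $n=r$ and $\beta=B_{2r}/(2r-1)!$, where $B_{2r}$ is the Bernoulli number. For $r=2$, $\beta=-1/180$.
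\end{lemma}
\begin{proof}
Let $B=F''$. Since $\sum\phi_k=1$,
\[
F(U_h)=\sum_kF(Y_k)\phi_k-\tfrac14\sum_{k,l}B(Y_k-Y_l,Y_k-Y_l)\phi_k\phi_l .
\]
Insert this in \eqref{24}. The cardinal B-spline is even, so we obtain \eqref{25} with finitely many odd coefficients, except that $\dot Y$ is multiplied by the mass matrix. By Poisson's summation formula the symbol of this matrix is the positive, even trigonometric polynomial $(2\sin\frac\xi2)^{2r}\sum_m(\xi+2\pi m)^{-2r}$. Its inverse is a convolution with an even, exponentially decaying sequence of sum one. Applying the inverse gives \eqref{25}, with
\[
\sum_kd_ke^{ik\xi}=i\,\frac{\sum_m(\xi+2\pi m)^{1-2r}}{\sum_m(\xi+2\pi m)^{-2r}}
=i\xi-2ri\,\xi^{2r+1}\sum_{m\ne0}(2\pi m)^{-2r}+O(\xi^{2r+3}).
\]
The last sum equals $|B_{2r}|/(2r)!$, which gives $\beta$. Finally, $Y_j(-T_0)$ is the value at $x_j$ of the convolution of $U_0$ with an even, exponentially decaying kernel of width $h$ and integral one. This gives \eqref{27}.
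\end{proof}

We also let $D_h$, $B_h$ and $\cN$ act on functions of $x$, by replacing $G_{j+k}$ with $G(x+kh)$. The residual of a function $V$ is $\cR(V)=V_t+\cN(V)$.

\begin{lemma}\label{L22}
There are finite signed measures $m_0,\dots,m_3$, independent of $h$, such that, with $M_iG=\int G(\cdot+hs)\,dm_i(s)$,
\begin{align}
D_hG&=M_0G_x=G_x+h^{2n}M_1\partial_x^{2n+1}G=G_x+\beta h^{2n}\partial_x^{2n+1}G+h^{2n+2}M_2\partial_x^{2n+3}G,\label{28}\\
B_h(V,W)&=h^2\partial_x\int B\bigl(V_x(\cdot+hs),W_x(\cdot+hs')\bigr)\,dm_3(s,s').\label{29}
\end{align}
\end{lemma}
\begin{proof}
Taylor's formula with integral remainder and \eqref{26} give \eqref{28}. Let
\[
G_{kl}(x)=B\bigl(V(x+kh)-V(x+lh),\,W(x+kh)-W(x+lh)\bigr).
\]
Then $G_{-k,-l}(x)=G_{kl}(x-(k+l)h)$, so that
\[
B_h(V,W)=\frac1{2h}\sum_{k,l} c_{kl}\bigl[G_{kl}(x)-G_{kl}(x-(k+l)h)\bigr].
\]
Writing the three differences as integrals of derivatives gives \eqref{29}.
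\end{proof}

We now fix $K\geq1$, work on $-T_0\le t\le K\ve^2$, and introduce the scales
\begin{equation}
\ve=h^{2n/(6n+1)},\qquad \ell=\ell(t)=(\ve^2+t_-)^{1/2}. \label{210}
\end{equation}
We shall often use the relations $h^{2n}=\ve^{6n+1}$ and $h\le\ve^3\le\ell^3$. Near a breaking point we put
\[
y=x-x_*-\lambda_*t,\qquad \rho=\ell+|y|^{1/3}.
\]
Let $g=g(t)$ be a positive function, which may depend on $h$. For a function $f(x,t)$, which may also depend on $h$, we write
\[
\begin{array}{lll}
f\in\cO_p(g)&\text{if}&\|\partial_x^jf\|_{L^p}\le C_j\ell^{-3j}g,\qquad p=2,\infty,\\[2pt]
f\in\cW(g)&\text{if}&\|(\rho/\ell)^2\partial_x^jf\|\le C_j\ell^{-3j}g,\\[2pt]
f\in S^k&\text{if}&|\partial_x^jf|\le C_j\rho^{k-3j},
\end{array}
\]
in each case for all $j\ge0$ and all $t$. In formulas, the name of a class stands for an element of it. Leibniz's rule and Sobolev's inequality give
\begin{equation}
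\begin{gathered}
\cO_\infty(g_1)\cO_p(g_2)\subset\cO_p(g_1g_2),\qquad \cO_2(g)\subset\cO_\infty(\ell^{-3/2}g),\qquad S^kS^l\subset S^{k+l},\\
S^k\subset\cO_2(\ell^{k+3/2})\quad(k<-\tfrac32),\qquad S^k\,\cW(g)\subset\cO_2(\ell^kg)\quad(k\le2).
\end{gathered}\label{211}
\end{equation}
Smooth functions of elements of $\cO_\infty(1)$ belong to $\cO_\infty(1)$, and the operators $M_i$ preserve the classes $\cO_p$.

We say that a function $G(\alpha,t)$ has \emph{order} $k$ if $|\partial_\alpha^jG|\le C_j(\ell+|\alpha|)^{k-j}$ for all $j$. A fixed smooth function has order $k$ near the origin if its Taylor series contains no monomial $\alpha^it^j$ with $i+2j<k$.

\begin{lemma}\label{L23}
Let $\cY$ have order $3$ on an interval containing $\alpha=0$, and suppose $-\cY_\alpha\ge c(\ell+|\alpha|)^2$. Let $\alpha(y,t)$ be defined by $y=\cY(\alpha,t)$. Then $\ell+|\alpha|$ is comparable to $\rho$, and $G(\alpha(y,t),t)\in S^k$ whenever $G$ has order $k$.
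\end{lemma}
\begin{proof}
We have $|y|\le C(\ell+|\alpha|)^3$ and $c|\alpha|^3\le|y-\cY(0,t)|\le|y|+C\ell^3$. Since $1/\cY_\alpha$ has order $-2$, the operator $\partial_y=\cY_\alpha^{-1}\partial_\alpha$ lowers the order by $3$.
\end{proof}

\begin{lemma}\label{L24}
Let $\nu>2\kappa\ge0$ and $\varphi\ge0$. Suppose that on $[t_1,t_2]$, where $t_2\le K\ve^2$,
\[
E'\le(\kappa\ell^{-2}+\varphi)E+\ell^{-\nu-2},\qquad E\ge0,\qquad E(t_1)\le\ell(t_1)^{-\nu}.
\]
Then $E\le C\ell^{-\nu}$, where $C$ depends only on $\kappa,\nu,K$ and $\int\varphi\,dt$.
\end{lemma}
\begin{proof}
For $s\le t$ we have $\exp\int_s^t\kappa\ell^{-2}\le e^{\kappa K}(\ell(s)/\ell(t))^{2\kappa}$. Also $\int_{-\infty}^t\ell^{2\kappa-\nu-2}ds\le C\ell(t)^{2\kappa-\nu}$. The result follows from Gronwall's lemma.
\end{proof}

\section{Existence and properties of the limiting profile}
Let $\cU^0(X,T)$ be a real root of largest modulus of $X=T\cU^0-(\cU^0)^3$. For $T\le0$ this is a solution of $\cU_T+\cU\cU_X=0$ that breaks at the origin, with $\cU^0(X,0)=-X^{1/3}$. We look for a solution of
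\begin{equation}
\cU_T+\cU\cU_X+\partial_X^{2n+1}\cU=0,\qquad (X,T)\in\R^2, \label{31}
\end{equation}
that approaches $\cU^0$ as $T\to-\infty$. In this section we use the notation and the last two lemmas of Section 2 with $\ve=1$ and $(y,t)=(X,T)\in\R\times(-\infty,K]$.

We first smooth out $\cU^0$. Let $\zeta_1,\zeta_2$ be smooth functions with values in $[0,1]$. Let $\zeta_1=0$ on $(-\infty,-2]$ and $\zeta_1=1$ on $[-1,\infty)$. Let $\zeta_2=1$ on $[-1,1]$ and $\zeta_2=0$ outside $[-2,2]$. Put $\gamma(s,T)=(K+2)\zeta_1(T)\,s\,\zeta_2(s/s_0)$. If $s_0$ is large enough, then
\begin{equation}
-\partial_s(Ts-s^3-\gamma)\ge c(\ell+|s|)^2\qquad\text{for }T\le K. \label{32}
\end{equation}
Define $\bU$ by $X=T\bU-\bU^3-\gamma(\bU,T)$. Then $\bU=\cU^0$ outside a bounded set, and $\bU\in S^1$ by Lemma \ref{L23}. Since $|\cU^0_X|\le1/|T|$ for $T<0$,
\begin{equation}
\|\bU_X\|_\infty\le\ell^{-2}+C\ell^{-4}. \label{33}
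\end{equation}
Moreover, $\bU_T+\bU\,\bU_X=\gamma_T(\bU,T)\bU_X$ has bounded support.

\begin{proposition}\label{P31}
For each $n\ge1$ there is exactly one smooth solution $\cU$ of \eqref{31} such that
\[
\cU-\cU^0\in L^\infty_{\rm loc}(\R;L^2),\qquad \cU_X\in L^\infty_{\rm loc}(\R;H^m)\ \text{ for all }m,\qquad \lim_{T\to-\infty}|T|^{1/2}\|\cU-\cU^0\|=0 .
\]
For every $K$, the function $v=\cU-\bU$ belongs to $\cW(\ell^{3/2-6n})$ on $T\le K$.
\end{proposition}
\begin{proof}
The equation for $v$ is
\begin{equation}
v_T+(\bU v)_X+vv_X+\partial_X^{2n+1}v=f,\qquad f=-(\bU_T+\bU\,\bU_X+\partial_X^{2n+1}\bU)\in S^{-6n-2}. \label{34}
\end{equation}
We solve it first for $T\ge T_1$ with $v(T_1)=0$, and with $\bU$ and $f$ multiplied by $\zeta_2(X/\ell(T_1)^6)$. This truncation preserves \eqref{33} and the bounds in $S^1$ and $S^{-6n-2}$, uniformly in $T_1$. The truncated problem has smooth, compactly supported coefficients. By the standard energy method it has a local solution in the Schwartz class, which continues as long as $\int\|v_X\|_\infty dT$ is finite, cf.\ \cite{sa}, \cite{ka}. We derive bounds that do not depend on $T_1$.

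Let $N_m=\|\partial_X^mv\|$. Differentiate \eqref{34} $m$ times and multiply by $\partial_X^mv$. The dispersive term drops out, and $|(\partial_X^m(vv_X),\partial_X^mv)|\le C_m\|v_X\|_\infty N_m^2$. Hence, by \eqref{33},
\[
N_m'\le\bigl[(m+\tfrac12)\ell^{-2}+C\ell^{-4}+C_m\|v_X\|_\infty\bigr]N_m+C\sum_{j<m}\ell^{-2-3(m-j)}N_j+C\ell^{-6n-1/2-3m}.
\]
Since $6n-\frac32+3m>2m+1$, Lemma \ref{L24} and induction on $m$ give
\begin{equation}
N_m\le C_m\ell^{3/2-6n-3m}, \label{35}
\end{equation}
with constants that depend on $\int_{T_1}^T\|v_X\|_\infty$. While this integral is at most $1$, \eqref{35} yields $\|v_X\|_\infty\le C\ell^{-6n-3}$. By continuity, the integral therefore stays below $1$ up to a time $T_2$ that does not depend on $T_1$.

On $[T_2,K]$ the norm $N_0$ stays bounded, because $C_0=0$ in the inequality for $N_0'$. The functional
\[
I(v)=\int\bigl[\tfrac12(\partial_X^nv)^2+\tfrac{(-1)^n}6v^3\bigr]dX
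\]
is conserved by \eqref{31}. Thus $\frac{d}{dT}I=(I'(v),f-(\bU v)_X)$. After integration by parts only derivatives of $\bU$ occur here, and the right-hand side is at most $C(1+N_n^2)$. Since $|\int v^3|\le CN_n^{1/(2n)}$, Gronwall's lemma bounds $N_n$. If $n=1$, we repeat this argument with the KdV invariant $\int(\frac12v_{XX}^2-\frac56vv_X^2+\frac5{72}v^4)\,dX$ and obtain a bound for $N_2$. In all cases $\|v_X\|_\infty$ is bounded on $[T_2,K]$. So \eqref{35} holds on $[T_1,K]$.

Next, $g=Xv$ satisfies
\[
g_T+(\bU g)_X+vg_X+\partial_X^{2n+1}g=Xf+\bU v+v^2+(2n+1)\partial_X^{2n}v .
\]
Young's inequality gives $|\bU|\le C\ell+\frac18|X|\ell^{-2}$. Therefore
\[
\|g\|'\le(\tfrac58\ell^{-2}+C\ell^{-4})\|g\|+C\ell^{5/2-6n}.
\]
As $6n-\frac92>\frac54$, Lemma \ref{L24} gives $\|Xv\|\le C\ell^{9/2-6n}$. We let $T_1\to-\infty$. By the Arzel\`a--Ascoli theorem a subsequence converges to a smooth solution of \eqref{34} with the same bounds.

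These bounds say that $\tilde v(s)=\ell^{6n}v(\ell^3s,T)$ is bounded in every $H^m$ and that $s\tilde v$ is bounded in $L^2$. On each interval $J_k=[k,k+1]$ we have
\[
\|\tilde v\|_{H^j(J_k)}\le C\|\tilde v\|_{L^2(J_k)}^{2/3}\|\tilde v\|_{H^{3j}(J_k)}^{1/3}.
\]
Multiply by $(1+|k|)^{2/3}$, square, sum over $k$, and use H\"older's inequality. This bounds $\|(1+|s|)^{2/3}\partial_s^j\tilde v\|$, so that $v\in\cW(\ell^{3/2-6n})$.

Finally, if $g$ is the difference between $\cU$ and another solution in the stated class, then
\begin{equation}
\|g\|'\le\tfrac12\|\cU_X\|_\infty\|g\|\le(\tfrac12\ell^{-2}+C\ell^{-4})\|g\|. \label{36}
\end{equation}
The integration by parts is legitimate because $\cU$ grows sublinearly in $X$. Hence $\|g(T)\|\le C|T_1|^{1/2}\|g(T_1)\|$, which tends to zero as $T_1\to-\infty$. This proves uniqueness. It also shows that the solutions constructed for different $K$ coincide.
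\end{proof}

\section{Consistency estimates near the breaking time}
From now on $U$ satisfies (B), and \eqref{25} is a centred scheme of order $2n$. For each breaking point we define the real number $a$ by
\begin{equation}
a^{6n+1}=\beta\lambda_*(h/b)^{2n}. \label{41}
\end{equation}
Thus $a=a_*\ve$, where $a_*\ne0$ does not depend on $h$. We use Section 3, with $K$ enlarged if necessary, in the variables $X=y/(ba^3)$, $T=t/(ba^2)$. Put
\[
q=a\,\bU(X,T),\qquad p_0=a\,v(X,T),\qquad \sigma=h^{2n}\ell^{3/2-6n}=\ell^{5/2}(\ve/\ell)^{6n+1}.
\]
By Proposition \ref{P31}, $p_0\in\cW(\sigma)\subset\cO_\infty(\ell)$. By \eqref{41}, the function $q+p_0=a\,\cU(X,T)$ is an exact solution of
\begin{equation}
\mathcal E(Q):=Q_t+(\lambda_*+Q)Q_x+\beta\lambda_*h^{2n}\partial_x^{2n+1}Q=0 . \label{42}
\end{equation}

We call a function \emph{negligible} if it belongs to $\cO_2(\sigma/\ell)$, and write $f\equiv g$ if $f-g$ is negligible. By \eqref{211}, the following are negligible:
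\begin{itemize}
\item elements of $h^{2n}S^{-6n-1}$;
\item elements of $S^0$ that are supported where $\rho\le C\ve$;
\item $S^{-1}p$ and $S^2p_x$, for $p\in\cW(\sigma)$.
\end{itemize}

We first construct a smooth background. Extend $\cX$ and $\cZ$ smoothly to small $t>0$. Then \eqref{23} holds up to smooth functions that vanish for $t\le0$. We call such functions \emph{flat}. For $t\le K\ve^2$ they are $O(\ve^N)$, with all their derivatives, for every $N$. Let $\Gamma(\alpha,t)=ba^3\gamma(\alpha/a,t/(ba^2))$, and define $\bar w,\bar z$ by
\begin{equation}
x=\cX(\alpha,t)-\Gamma(\alpha,t),\qquad \bar w=w_*+\alpha,\qquad\bar z=\cZ(\alpha,t). \label{43}
\end{equation}
We write $\bar\lambda,\bar\mu$ for the eigenvalues at $(\bar w,\bar z)$.

\begin{lemma}\label{L41}
There are $x^0,t^0>0$, independent of $h$, such that \eqref{43} defines smooth functions on the rectangle $\Omega_*=\{|x-x_*|\le x^0,\ -t^0\le t\le K\ve^2\}$. On $\Omega_*$,
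\begin{gather}
q\in S^1,\qquad\bar w-w_*-q\in S^2,\qquad \bar z-z_*\in S^2,\qquad\bar z_x\in S^0,\label{44}\\
0<-\bar w_x\le\ell^{-2}+C(\ell^{-1}+\ve^2\ell^{-4}),\label{45}\\
\bar w_t+\bar\lambda\bar w_x\equiv q_t+(\lambda_*+q)q_x,\qquad \bar z_t+\bar\mu\bar z_x\equiv0.\label{46}
\end{gather}
\end{lemma}
\begin{proof}
By (B) and \eqref{23},
\[
\cX=x_*+\lambda_*t+t\alpha-b\alpha^3+\cX_1,
\]
where $\cX_1$ has order $4$. The functions $\cZ-z_*$ and $\cZ_\alpha$ have order $2$. The functions $\Gamma$ and $\Gamma_t$ have orders $3$ and $1$, and they vanish unless $\ell+|\alpha|\le C\ve$.

For $0\le s\le1$ let $\cY^s=t\alpha-b\alpha^3-\Gamma+s\cX_1$. By \eqref{32}, $\cY^s$ satisfies the hypotheses of Lemma \ref{L23} for $|\alpha|$ and $t_-$ less than fixed small numbers. The inverse functions $\alpha^s(y,t)$ are therefore defined on a rectangle $\Omega_*$ as stated. We have $\alpha^0=q$ and $\alpha^1=\bar w-w_*$. If $G$ has order $k$, then
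\[
\partial_s[G(\alpha^s,t)]=-(G_\alpha\cX_1/\cY^s_\alpha)(\alpha^s,t)\in S^{k+1}
\]
uniformly in $s$. Hence $G(\alpha^1,t)-G(\alpha^0,t)\in S^{k+1}$. Since $\bar z_x=\cZ_\alpha/\cY^1_\alpha$, we obtain \eqref{44}. The bound \eqref{45} follows from \eqref{33} and from $\bar w_x-q_x\in S^{-1}$.

Differentiating \eqref{43} and the definition of $q$ gives
\[
\bar w_t+\bar\lambda\bar w_x=(\bar\lambda-\cX_t)\alpha^1_x+\Gamma_t(\alpha^1,t)\alpha^1_x,\qquad q_t+(\lambda_*+q)q_x=\Gamma_t(\alpha^0,t)\alpha^0_x .
\]
The factor $\bar\lambda-\cX_t$ is flat. The difference of the two terms containing $\Gamma_t$ lies in $S^2S^{-2}+S^1S^{-1}\subset S^0$, and it is supported where $\rho\le C\ve$. So it is negligible. Similarly,
\[
\bar z_t+\bar\mu\bar z_x=\frac{\cX_\alpha\cZ_t+(\bar\mu-\cX_t)\cZ_\alpha}{\cY^1_\alpha}+\frac{\Gamma_t\cZ_\alpha-\Gamma_\alpha\cZ_t}{\cY^1_\alpha}.
\]
The first numerator is flat. The second term lies in $S^0$ and is supported where $\rho\le C\ve$.
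\end{proof}

We take the rectangles $\Omega_*$ of the different breaking points disjoint, with $t^0<T_0$. Let $\chi(x,t)$ be a fixed smooth function which equals $1$ near $(x_*,0)$ and is supported in $|x-x_*|<x^0$, $|t|<t^0$. Put $p=\chi p_0\in\cW(\sigma)$. On $\Omega_*$ we define $V_0$ by its Riemann invariants
\begin{equation}
w=\bar w+p,\qquad z=\bar z. \label{47}
\end{equation}
Near the lateral and lower sides of $\Omega_*$ this function is independent of $h$, and equals $U$ for $t\le0$. Outside the rectangles we let $V_0$ be $U$ for $t\le0$, and for $t>0$ a fixed smooth extension of $U$ that matches \eqref{47}. The values of $V_0$ lie in a fixed compact subset of $\cD$, and $V_0(-T_0)=U_0$.

\begin{proposition}\label{P41}
We have $V_{0x}\in\cO_2(\ell^{-1/2})\subset\cO_\infty(\ell^{-2})$, and
\begin{equation}
V_{0t}+F(V_0)_x\in\cO_\infty(\ell^{-1}),\qquad \cR(V_0)\in\cO_2(h^2\ell^{-11/2}). \label{48}
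\end{equation}
\end{proposition}
\begin{proof}
The first statement follows from \eqref{44} and $\sigma\le\ell^{5/2}$. We claim that
\begin{equation}
V_{0t}+F(V_0)_x+\beta h^{2n}\partial_x^{2n+1}F(V_0)\equiv0 . \label{49}
\end{equation}
Outside the rectangles the left-hand side is a flat function plus $h^{2n}$ times a fixed smooth function. So it suffices to work on $\Omega_*$.

First, $\mathcal E(q+p)\equiv0$. Indeed, by \eqref{42}, $\mathcal E(q+p)=\mathcal E(q+\chi p_0)-\chi\mathcal E(q+p_0)$, and this equals
\[
(1-\chi)\mathcal E(q)+\bigl(\chi_t+(\lambda_*+q+p)\chi_x\bigr)p_0+\chi(\chi-1)p_0p_{0x}+\beta\lambda_*h^{2n}[\partial_x^{2n+1},\chi]p_0 .
\]
Since $\rho\ge c$ on the support of $1-\chi$, the function $1-\chi$ belongs to every $S^k$. The first term thus lies in $h^{2n}S^{-6n-1}$, and the third in $\cO_\infty(\ell)S^2p_{0x}$. The other two lie in $\cO_2(\sigma)$.

Next, by \eqref{44} and $\lambda_w(U_*)=1$,
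\[
\bar\lambda=\lambda_*+q+S^2,\qquad\lambda(V_0)-\bar\lambda=p+S^1p+\cO_\infty(1)p^2,\qquad w_x=(q+p)_x+S^{-1}.
\]
Together with \eqref{46} this gives
\[
w_t+\lambda w_x\equiv(q+p)_t+(\lambda_*+q+p)(q+p)_x+S^2p_x+S^{-1}p+\bigl(S^1p+\cO_\infty(1)p^2\bigr)w_x .
\]
The expression in the last parentheses lies in $\cO_2(\ell\sigma)$, and $w_x\in\cO_\infty(\ell^{-2})$. Hence the last three terms are negligible. Writing $G=\beta\lambda_*h^{2n}\partial_x^{2n+1}(q+p)$, we obtain
\[
w_t+\lambda w_x\equiv-G,\qquad z_t+\mu z_x\equiv(\mu(V_0)-\bar\mu)\bar z_x\equiv0 .
\]
At $V_0$ the vector $\partial U/\partial w$ equals $\be_*+S^1+\cO_\infty(1)p$. The products $S^1G$ and $pG$ are negligible by \eqref{211}. So \eqref{22} gives $V_{0t}+F(V_0)_x\equiv-G\be_*$. On the other hand,
\[
F(V_0)=F(U_*)+\lambda_*(q+p)\be_*+S^2+\cO_2(\ell\sigma),
\]
whence $\beta h^{2n}\partial_x^{2n+1}F(V_0)\equiv G\be_*$. This proves \eqref{49}.

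The first part of \eqref{48} follows from \eqref{49}, because $h^{2n}\ell^{-6n-2}\le\ell^{-1}$. For the second part we use Lemma \ref{L22}. The left-hand side of \eqref{49} lies in $\cO_2(h^{2n}\ell^{1/2-6n})$. The last term of \eqref{28} contributes $\cO_2(h^{2n+2}\ell^{-6n-13/2})$. By \eqref{29}, $B_h(V_0,V_0)\in\cO_2(h^2\ell^{-3}\ell^{-2}\ell^{-1/2})$. Each of these three bounds is at most $h^2\ell^{-11/2}$.
\end{proof}

We turn to the linearized differential operator $\mathcal LW=W_t+(A(V_0)W)_x$. Each $x$-derivative increases the growth rate of its solutions by only $\ell^{-2}$. By Lemma \ref{L24} this costs a factor $\ell^{-2}$, whereas the classes $\cO_2$ allow $\ell^{-3}$.

\begin{lemma}\label{L42}
Let $\nu>2$ and $f\in\cO_2(\ell^{-\nu-2})$. Let $\mathcal LW=f$, with $W(-T_0)$ bounded in every $H^m$. Then $W\in\cO_2(\ell^{-\nu})$.
\end{lemma}
\begin{proof}
Put $\psi=R'(V_0)W$ and $(w,z)=R(V_0)$. Differentiating the identity \eqref{22} in the direction $W$ and using \eqref{48}, we find
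\begin{align*}
\psi_{1t}+\lambda\psi_{1x}+w_x(\lambda_w\psi_1+\lambda_z\psi_2)&=\cO_\infty(\ell^{-1})\psi+\cO_2(\ell^{-\nu-2}),\\
\psi_{2t}+\mu\psi_{2x}+z_x(\mu_w\psi_1+\mu_z\psi_2)&=\cO_\infty(\ell^{-1})\psi+\cO_2(\ell^{-\nu-2}).
\end{align*}
We argue by induction on $m$, assuming that $\|\partial_x^j\psi\|\le C\ell^{-\nu-3j}$ for $j<m$. Then $\Psi=\partial_x^m\psi$ satisfies
\[
\Psi_{1t}+\lambda\Psi_{1x}+\bigl(m\lambda(V_0)_x+\lambda_ww_x\bigr)\Psi_1+\lambda_zw_x\Psi_2=f_1,
\]
and the analogous equation for $\Psi_2$, where $\|f_i\|\le C\ell^{-1}\|\Psi\|+C\ell^{-\nu-2-3m}$.

We define weights $\omega_1,\omega_2$, equal to $1$ outside the rectangles. On a rectangle where $w$ breaks we put
\[
\omega_1=1,\qquad\omega_2=\exp\bigl(M\operatorname{sign}(\mu-\lambda)\,\chi\,(w-w_*)\bigr),
\]
with $M$ to be chosen. Where $z$ breaks we exchange the roles of the two families. Let $E^2=\int(\omega_1\Psi_1^2+\omega_2\Psi_2^2)\,dx$. Then $EE'=\int\mathcal Q\,dx+\sum_i(\omega_if_i,\Psi_i)$, where $\mathcal Q$ is the sum of
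\[
\Bigl[\tfrac12(\omega_{1t}+\lambda\omega_{1x})-\omega_1\bigl((m-\tfrac12)\lambda(V_0)_x+\lambda_ww_x\bigr)\Bigr]\Psi_1^2-\omega_1\lambda_zw_x\Psi_1\Psi_2
\]
and the analogous expression for the second family. Outside the rectangles the coefficients of $\mathcal Q$ are bounded.

Let $\varphi=\ell^{-1}+\ve^2\ell^{-4}$, and note that $\int\varphi\,dt\le C$. On a rectangle where $w$ breaks, the quantities $z_x$, $p_x$, $\rho\bar w_x$ and $w_t+\lambda w_x$ are $O(\varphi)$. Also $V_0-U_*$ and $\omega_2-1$ are $O(\rho)$, and $\bar w_x<0$. Therefore, up to $O(\varphi)|\Psi|^2$,
\[
\mathcal Q=|\bar w_x|\Bigl[(m+\tfrac12)\Psi_1^2+\lambda_z\Psi_1\Psi_2+\bigl((m-\tfrac12)\mu_w-\tfrac M2|\lambda-\mu|\bigr)\Psi_2^2\Bigr],
\]
with the coefficients evaluated at $U_*$. (The constant factor applied to $w$ in (B) affects only the coefficient of $\Psi_1\Psi_2$.) For $M=M(m)$ large, the bracket is at most $(m+1)\Psi_1^2$. By \eqref{45},
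\[
E'\le\bigl((m+1)\ell^{-2}+C\varphi\bigr)E+C\ell^{-\nu-2-3m}.
\]
Since $\nu+3m>2(m+1)$, Lemma \ref{L24} completes the induction.
\end{proof}

\begin{proposition}\label{P42}
For every $N\ge1$ there is a smooth function $V_N$ such that $V_N(-T_0)=U_0^h$ and
\begin{equation}
V_N-V_0\in\cO_2(h^2\ell^{-7/2}),\qquad \cR(V_N)\in\cO_2\bigl(h^2\ell^{-11/2}(\ve/\ell)^{6N}\bigr). \label{410}
\end{equation}
\end{proposition}
\begin{proof}
Put $V_{m+1}=V_m+W_m$, where $\mathcal LW_m=-\cR(V_m)$. We take $W_0(-T_0)=U_0^h-U_0$, and $W_m(-T_0)=0$ for $m\ge1$. By Proposition \ref{P41}, \eqref{410} holds with $N=0$. Suppose that it holds with $N=m$. Lemma \ref{L42}, with $\nu=\frac72+6m$, and \eqref{27} give
\[
W_m\in\cO_2(g),\qquad g=h^2\ell^{-7/2}(\ve/\ell)^{6m}.
\]
Let $\bar A=\int_0^1A(V_m+sW_m)\,ds$, so that $\bar A-A(V_0)\in\cO_\infty(h^2\ell^{-5})$. Then
\[
\cR(V_{m+1})=(D_h-\partial_x)\bigl(A(V_0)W_m\bigr)+D_h\bigl((\bar A-A(V_0))W_m\bigr)+B_h(V_m+V_{m+1},W_m).
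\]
By Lemma \ref{L22}, the first term lies in $\cO_2(h^{2n}\ell^{-6n-3}g)$ and the other two lie in $\cO_2(h^2\ell^{-8}g)$. Both bounds are at most $C\ell^{-2}(\ve/\ell)^6g$. This is \eqref{410} with $N=m+1$.
\end{proof}

\section{Error estimates up to and beyond the breaking time}
For grid functions we put $|\theta|^2=h\sum_j|\theta_j|^2$, $|\theta|_\infty=\max_j|\theta_j|$, and $(\nabla\theta)_j=(\theta_{j+1}-\theta_j)/h$. By \eqref{26},
\[
|D_h\theta|\le C|\nabla\theta|\le Ch^{-1}|\theta| .
\]
Functions of $x$ are identified with their values at the points $x_j$. If $f\in\cO_2(g)$, then $|f|+\ell^3|\nabla f|\le Cg$, because $h\le\ell^3$.

\begin{proposition}\label{P51}
For $h$ sufficiently small, the solution of \eqref{25}, \eqref{27} exists on $[-T_0,K\ve^2]$ and satisfies
\begin{equation}
\|U_h-V_0\|\le Ch^2\ell^{-7/2},\qquad\|U_h-V_0\|_\infty\le Ch^2\ell^{-5}. \label{51}
\end{equation}
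\end{proposition}
\begin{proof}
Let $V=V_N$, with $N$ to be chosen. By Proposition \ref{P41}, \eqref{410} and $h^2\ell^{-6}\le h^{2/(6n+1)}$, for $h\le h_0(N)$ we have
\begin{equation}
\|V_x\|_\infty+\|V_t\|_\infty\le C\ell^{-2},\qquad\|V_{xx}\|_\infty\le C\ell^{-5}, \label{52}
\end{equation}
with $C$ \emph{independent of $N$}. In this proof, constants that depend on $N$ are written $C_N$.

Put $\theta=Y-V$ and $\xi=\nabla\theta$, so that $\theta(-T_0)=0$. We work on the maximal interval on which
\begin{equation}
|\theta|_\infty\le h\ell^{-2}. \label{53}
\end{equation}
Since $h\ell^{-2}\le\ve$, the values of $Y$ remain in a compact subset of $\cD$ there. With $A=A(V)$,
\begin{align*}
\theta_t+D_h(A\theta)&=-f-\cR(V),\\
\xi_t+D_h(A\xi)&=-\nabla f-\nabla\cR(V)-D_h\bigl((\nabla A)\theta_{\cdot+1}\bigr),
\end{align*}
where
\[
f=D_hG+B_h(2V+\theta,\theta),\qquad G=F(V+\theta)-F(V)-A\theta .
\]
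Taylor's theorem gives $|G|\le C|\theta|_\infty|\theta|$ and $|\nabla G|\le C|\theta|_\infty(|\xi|+\ell^{-2}|\theta|)$. The differences of $2V+\theta$ that occur in $B_h$ are at most $C|k-l|h\ell^{-2}$. Hence, by \eqref{52} and \eqref{53},
\[
|f|\le C\ell^{-2}|\theta|,\qquad |\nabla f|+\bigl|D_h\bigl((\nabla A)\theta_{\cdot+1}\bigr)\bigr|\le C\ell^{-2}|\xi|+C\ell^{-5}|\theta| .
\]

Let $H=R'(V)^TR'(V)$. This matrix is uniformly positive definite, $HA$ is symmetric, and $H_t=O(\ell^{-2})$. Since $d_k$ is odd, every grid function $\theta$ satisfies
\[
h\sum_j\theta_j^TH_j\bigl(D_h(A\theta)\bigr)_j=\frac12\sum_{j,k}d_k\,\theta_j^T\bigl(H_jA_{j+k}-A_j^TH_{j+k}\bigr)\theta_{j+k}.
\]
The matrix in parentheses is $O(|k|h\ell^{-2})$, so the sum is $O(\ell^{-2}|\theta|^2)$. Put $|\theta|_H^2=h\sum\theta_j^TH_j\theta_j$ and $E=|\theta|_H+\ell^3|\xi|_H$. As $\ell$ is nonincreasing, we obtain
\[
E'\le C_0\ell^{-2}E+C_Nh^2\ve^{6N}\ell^{-11/2-6N},
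\]
where $C_0$ does not depend on $N$. Now fix $N$ with $\frac72+6N>2C_0$. Lemma \ref{L24} gives $E\le C_Nh^2\ell^{-7/2}$. By the discrete Sobolev inequality,
\[
|\theta|_\infty\le C\ell^{-3/2}E\le C_Nh^2\ell^{-5}\le C_Nh^{1/(6n+1)}\,h\ell^{-2}.
\]
For small $h$ this is strictly stronger than \eqref{53}. So the estimates hold on all of $[-T_0,K\ve^2]$.

Finally, write
\[
U_h-V_0=\sum_j\theta_j\phi_j+\Bigl(\sum_jV(x_j)\phi_j-V\Bigr)+(V-V_0).
\]
The local operator $V\mapsto\sum V(x_j)\phi_j$ reproduces linear functions. So the middle term is bounded in $L^p$, $p=2,\infty$, by $Ch^2\|V_{xx}\|_{L^p}$. Since $V_{xx}\in\cO_2(\ell^{-7/2})$, \eqref{51} follows from \eqref{410}.
\end{proof}

We can now prove the main results. By Lemma \ref{L21}, they hold with $n=r$ for the standard Galerkin approximations of \eqref{sw} and \eqref{ssw}.

\begin{theorem}\label{T1}
Let $U$ satisfy (B), and let $U_h$ be given by a centred scheme \eqref{25}, \eqref{27} of order $2n$. For $h$ sufficiently small and $-T_0\le t\le0$, with $\tau=|t|+h^{4n/(6n+1)}$,
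\begin{align}
\|U(t)-U_h(t)\|&\le C\bigl(h^2\tau^{-7/4}+h^{2n}\tau^{3/4-3n}\bigr)\le Ch^{5n/(6n+1)},\label{54}\\
\|U(t)-U_h(t)\|_\infty&\le C\bigl(h^2\tau^{-5/2}+h^{2n}\tau^{-3n}\bigr)\le Ch^{2n/(6n+1)}.\label{55}
\end{align}
\end{theorem}
\begin{proof}
Here $\tau=\ell^2$. For $t\le0$ the functions $\cX$ and $\cX-\Gamma$ are strictly monotone in $\alpha$, and they coincide unless $\ell+|\alpha|\le C\ve$. So the background \eqref{43} equals $U$ outside the set $\{\rho\le C\ve\}$, and differs from $U$ by $O(\ve)$ on that set. Since $p\in\cO_2(\sigma)$, it follows that
\[
\|V_0-U\|\le C\sigma,\qquad\|V_0-U\|_\infty\le C\ell^{-3/2}\sigma .
\]
Together with \eqref{51}, this gives the first inequalities in \eqref{54} and \eqref{55}. The second ones follow from $\ell\ge\ve$ and $h\le\ve^3$.
\end{proof}

\begin{theorem}\label{T2}
Assume the hypotheses of Theorem \ref{T1}. Let $\cU$ be the profile of Proposition \ref{P31}, and let $a=a_*h^{2n/(6n+1)}$ be given by \eqref{41}.

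\emph{(i)} Fix $K$ and a breaking point. Uniformly for $|t|\le Kh^{4n/(6n+1)}$ and $|x-x_*-\lambda_*t|\le Kh^{6n/(6n+1)}$,
\begin{equation}
U_h(x,t)=U_*+a\,\cU\Bigl(\frac{x-x_*-\lambda_*t}{ba^3},\frac t{ba^2}\Bigr)\be_*+O\bigl(h^{(2n+2)/(6n+1)}\bigr). \label{56}
\end{equation}

\emph{(ii)} Let $\Delta(X)=\cU(X,0)+X^{1/3}$. At the breaking time,
\begin{align*}
\lim_{h\to0}h^{-5n/(6n+1)}\|U(0)-U_h(0)\|&=\Bigl(\sum b\,|a_*|^5|\be_*|^2\Bigr)^{1/2}\|\Delta\|,\\
\lim_{h\to0}h^{-2n/(6n+1)}\|U(0)-U_h(0)\|_\infty&=\max\bigl(|a_*||\be_*|\bigr)\,\|\Delta\|_\infty ,
\end{align*}
where the sum and the maximum are taken over the breaking points. Both limits are finite and positive.
\end{theorem}
\begin{proof}
In the region of (i) we have $\chi=1$ and $\rho\le C\ve$. By \eqref{44} and \eqref{47}, $V_0=U_*+(q+p_0)\be_*+O(\ve^2)$ there. Since $\ve^2\le h^2\ve^{-5}=h^{(2n+2)/(6n+1)}$, \eqref{56} follows from \eqref{51}.

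For (ii), let $t=0$, and let $M$ be large and fixed. For $|y|\le M\ve^3$, hypothesis (B) gives $U=U_*-(y/b)^{1/3}\be_*+O(\ve^2)$. Hence, on this interval,
\[
V_0-U=a\,\Delta\bigl(y/(ba^3)\bigr)\be_*+O(\ve^2).
\]
On the rest of $\Omega_*$ the background equals $U$, so that $|V_0-U|\le C|p_0|$. Outside the rectangles $V_0=U$. Now $v(\cdot,0)\in H^1(\R)$. Therefore these remaining parts contribute at most $\delta(M)\ve^{5/2}$ to the $L^2$ norm and $\delta(M)\ve$ to the maximum norm, where $\delta(M)\to0$ as $M\to\infty$. By \eqref{51}, $U_h-V_0$ is $o(\ve^{5/2})$ in $L^2$ and $o(\ve)$ in $L^\infty$. Letting $h\to0$ and then $M\to\infty$ gives the two limits.

The function $\Delta$ is continuous, and it equals $v(\cdot,0)$ for large $|X|$. It does not vanish identically, because $\cU(\cdot,0)$ is smooth and $X^{1/3}$ is not.
\end{proof}

\section{Remarks}
\subsection{Wall boundary conditions}
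Consider \eqref{sw} or \eqref{ssw} on $[0,1]$ with $u(0,t)=u(1,t)=0$. Discretize by continuous, piecewise linear functions on a uniform mesh, as in Section 4 of \cite{ad}. Extend $\eta_0$ evenly and $u_0$ oddly to functions of period $2$. The solution of the periodic problem \eqref{24} keeps this symmetry, by uniqueness. Its restriction to $[0,1]$ is the Galerkin solution of the problem with walls.

Theorems \ref{T1} and \ref{T2} therefore apply with $n=2$ whenever the reflected solution satisfies (B). The sum in Theorem \ref{T2} then runs over the breaking points in $(0,1)$. For fixed $t<0$, \eqref{54} and \eqref{55} give the order $h^2$ found in \cite{ad}. At $t=0$ the orders are exactly $10/13$ and $4/13$. For cubic periodic splines they are $4/5$ and $8/25$.

\subsection{Second-order schemes and Dubrovin's conjecture}
The piecewise linear Galerkin method with lumped mass matrix is a centred scheme with $n=1$ and $\beta=1/6$. The same is true, for any flux, of the central-difference scheme
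\begin{equation}
\dot Y_j+\frac{F(Y_{j+1})-F(Y_{j-1})}{2h}=0. \label{61}
\end{equation}
For \eqref{sw}, the system \eqref{61} is Hamiltonian, with Hamiltonian $\frac h2\sum_j(\eta_j^2+(1+\eta_j)u_j^2)$.

Now take $F(v,u)=(-u,-\Phi'(v))$, with $\Phi$ smooth and $\Phi''>0$, and an even number of sites. Then the values of $v$ at odd sites and of $u$ at even sites form the Fermi--Pasta--Ulam chain with potential $\Phi$. The Riemann invariants $u\mp\int\sqrt{\Phi''}\,dv$ are global coordinates, and the characteristic speeds never vanish.

For all these lattices, \eqref{56} has amplitude $h^{2/7}$, space scale $h^{6/7}$, time scale $h^{4/7}$, and remainder $O(h^{4/7})$. It remains to identify the profile. We use the known fact that $P_I^2$ is a symmetry reduction of the KdV equation, \cite{su}, \cite{du1}.

\begin{proposition}
For $n=1$ the profile $\cU$ satisfies
\begin{equation}
X=T\cU-\bigl(\cU^3+3\,\cU_X^2+6\,\cU\cU_{XX}+\tfrac{18}5\cU_{XXXX}\bigr). \label{62}
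\end{equation}
\end{proposition}
\begin{proof}
Let $g$ be the difference of the two sides of \eqref{62}. The operator $\partial_T+\cU\partial_X+\partial_X^3$ annihilates $X-T\cU$, by \eqref{31}. It also annihilates the expression in parentheses, which is a multiple of the variational derivative of the KdV invariant used in Section 3. Hence $g_T+\cU g_X+g_{XXX}=0$.

Write $\cU=\bU+v$. The function $X-T\bU+\bU^3$ has bounded support. Also $3\bU^2-T\in S^2$, $3\bU_X^2+6\bU\,\bU_{XX}\in S^{-4}$, and $v\in\cW(\ell^{-9/2})$. By \eqref{211}, with $\ve=1$, it follows that $g\in\cO_2(\ell^{-5/2})$. Thus $g$ satisfies \eqref{36} and $|T|^{1/2}\|g\|\to0$ as $T\to-\infty$. Therefore $g=0$.
\end{proof}

Up to a rescaling, \eqref{62} is the equation $P_I^2$. The function $\cU$ is real, has no poles for real $X$ and $T$, and behaves like $-X^{1/3}$ as $|X|\to\infty$. These are the properties by which the universal solution is specified in \cite{du1}. Theorem \ref{T2}(i) is therefore the formula conjectured in \cite{du2} and \cite{dgkm}, for the lattices above.

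\subsection{The limits of the analysis}
Theorem \ref{T2} follows the discrete solution for a time $Kh^{4n/(6n+1)}$ past breaking, with $K$ arbitrary but fixed. For \eqref{ssw}, convergence cannot extend to any fixed later time, by an argument of the kind used in \cite{bt}. The Galerkin solution conserves its $L^2$ norm, whereas an entropy solution that contains a shock has lost part of its own. So Theorem \ref{T1} covers the whole interval on which convergence to that solution in $L^2$ is possible.

We have not treated nonuniform meshes, time discretization, or degenerate breaking. Nor have we treated the sonic case $\lambda_*=0$, in which the dispersive term of \eqref{42} vanishes.

\end{document}
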